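\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\inte}{int}

\begin{document}

\title{The Menger sponge is homogeneously embedded in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A compactum $K\subseteq\R^m$ is homogeneously embedded if any of its points can be sent to any other by a homeomorphism of $\R^m$ that preserves $K$. Anderson proved in 1958 that the Menger sponge is homogeneous as an abstract space. We prove that it is homogeneously embedded in $\R^3$. More generally, Menger's $k$--dimensional compactum in $\R^m$ is homogeneously embedded if and only if $k\le m-2$. The main tool is a distance between polyhedral submanifolds of $\R^m$ that ignores small trivial handles.
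\end{abstract}

\maketitle

\section*{Introduction}

A compactum $K\subseteq\R^m$ is \emph{homogeneous} if for any $x,y\in K$ some homeomorphism of $K$ sends $y$ to $x$. It is \emph{homogeneously embedded} if this can be done by a homeomorphism of the pair $(\R^m,K)$. Closed connected smooth submanifolds are homogeneously embedded, and only submanifolds occur if the ambient homeomorphisms are required to be $C^1$ diffeomorphisms \cite{RSS}. Without differentiability there are many more examples, such as the wild knots of Bothe \cite{Bothe} and Shilepsky \cite{Shilepsky}.

We consider the $k$--dimensional compacta $M^m_k\subseteq\R^m$ of Menger \cite{Menger}. They include the Cantor set $M^1_0$, the Sierpi\'nski carpet $M^2_1$ and the sponge $M^3_1$. Anderson \cite{Anderson} proved that the sponge is homogeneous, and Bestvina \cite{Bestvina} extended this to $M^m_k$ for all $m\ge 2k+1$. In the trivial range $m\ge 2k+2$ one can pass from abstract homeomorphisms to ambient ones by means of unknotting theorems for tame compacta (see \cite{Bryant}, \cite{DV}). This breaks down for $m=2k+1$, where $k$--spheres can link. The sponge, for instance, contains all tame knots and many wild ones (\cite{Stanko}, \cite{HMVV}). The problem remains of deciding whether the theorems of Anderson and Bestvina have an ambient version in this critical dimension. We do not know where it was first raised in print. To our knowledge it was not even known whether the Menger curve has \emph{some} homogeneous embedding in $\R^3$.

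We solve this problem in all dimensions: $M^m_k$ is homogeneously embedded in $\R^m$ exactly when $k\le m-2$ (Theorem \ref{teo:main} and Corollary \ref{cor:class}). Thus a corner of the sponge sits in $\R^3$ in the same way as a point that lies on no face of any cube of the construction. The theorem also covers the range $k+2\le m\le 2k$. There it disagrees with a non-homogeneity statement attributed to Lewis \cite{Lewis}, as we discuss in Section \ref{sec:comp}.

The proof borrows two classical ideas. The first is the theorem of Reidemeister \cite{Reidemeister} and Singer \cite{Singer} that two Heegaard splittings agree after trivial handles are added. We prove a version with metric control, using Siebenmann's method of bisections \cite{Siebenmann}. The second is the construction of a homeomorphism from an approximately commutative ladder, as in the work of Mioduszewski \cite{Mioduszewski} and Elliott \cite{Elliott}. The codimension matters because removing a thin neighbourhood of an arc turns out to be a negligible operation when $k\le m-2$.

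Section \ref{sec:menger} recalls the construction of $M^m_k$. Section \ref{sec:stable} introduces the stable distance. In Section \ref{sec:filling} we attach to each polyhedral manifold a limit object, its filling, and approximate fillings by stages of Menger's construction. The main theorem is proved in Section \ref{sec:main}, and the last section compares it with earlier work.

The only background needed is elementary piecewise linear (PL) topology, for which we refer to Rourke and Sanderson \cite{RS}. Distances in $\R^m$ are measured with the maximum norm. The letter $c$ stands for positive constants that depend only on $m$ and may change from line to line.

\section{Menger compacta}\label{sec:menger}

Put $\eps_j=3^{-j}$. The \emph{grid of level $j$} is the tiling of $\R^m$ by cubes of side $\eps_j$ with vertices in $\eps_j\mathbb Z^m$.

\begin{definition}
Fix $0\le k<m$ and let $N_0=[0,1]^m$. Given $N_j$, which is a union of cubes of level $j$, divide each of these into $3^m$ cubes of level $j+1$. Keep those that occupy the middle third in at most $k$ coordinates, and call their union $N_{j+1}$. The \emph{Menger compactum} is $M^m_k=\bigcap_j N_j$.
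\end{definition}

\begin{example}\label{ex:extreme}
(1) For $k=0$ we get a product of Cantor sets. If $m\ge2$, the $2^m$ subcubes kept in a cube can be permuted at will, by translations, using a homeomorphism supported near that cube. An infinite composition of such maps shows that $M^m_0$ is homogeneously embedded.

(2) For $k=m-1$ the bounded complementary components are the interiors of the removed cubes. The origin lies on the boundary of a complementary component and the point $(\frac14,\ldots,\frac14)\in M^m_{m-1}$ does not. Hence $M^m_{m-1}$ is not homogeneously embedded.
\end{example}

From now on we assume that $1\le k\le m-2$ and write
\[M=M^m_k,\qquad r=m-k-1\ge1.\]

Let $B_j$ be the barycentric subdivision of the grid of level $j$. Let $\varphi_j:\R^m\to[0,1]$ be affine on the simplices of $B_j$, equal to $1$ at the centres of faces of dimension $\le k$ and to $0$ at the other centres. On a cube with centre $o$, the value $\varphi_j(p)$ is the $(k+1)$st smallest of the numbers $2|p_s-o_s|/\eps_j$. Therefore
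\[N_{j+1}=N_j\cap\{\varphi_j\ge 1/3\}.\]
The zero set $G_j$ of $\varphi_j$ consists of the points with at least $k+1$ coordinates in $\eps_j(\mathbb Z+\frac12)$, and has dimension $r$. Thus $N_{j+1}$ arises from $N_j$ by removing a regular neighbourhood of an $r$--dimensional polyhedron. In particular every $N_j$ is a PL manifold.

\begin{lemma}\label{lem:elem}
\begin{itemize}
\item[(i)] Let $d\ge\eps_j$. Two points of $N_j$ at distance at most $d$ are joined by a path in $N_j$ of diameter at most $6d$.
\item[(ii)] Let $F\subseteq\partial N_j$ be an $(m-1)$--face of the grid of level $j$. Its interior contains infinitely many points $p$ with the following property. For all large $i$, the point $p$ is a vertex of the grid of level $i$; the cube $W$ with centre $p$ and radius $\eps_i$ meets $N_j$ in one of its halves; and $\varphi_q>1/3$ on $\inte W$ for $j\le q<i$.
\end{itemize}
\end{lemma}
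\begin{proof}
(i) Let $Q\subseteq N_i$ be a cube of level $i\le j$. Since $k\ge1$, induction on $j-i$ shows that $N_j\cap Q$ is connected and contains the edges of $Q$. This settles the case $d\ge1$. Otherwise choose $i$ with $\eps_{i+1}\le d<\eps_i$. The two points lie in cubes of level $i$ of $N_i$ that share a vertex, so they are joined in $N_j$ by a path of diameter at most $2\eps_i\le6d$.

(ii) After rescaling we may take $j=0$, with $F$ the face $x_m=0$ of $[0,1]^m$. Let $p=(3^{-a_1},\ldots,3^{-a_{m-1}},0)$ with distinct positive integers $a_s$, and let $i>\max a_s$. The $s$th side of $W$ meets the open middle third of an interval of level $q<i$ only when $s<m$ and $q=a_s-1$. For each $q$ this happens in at most one coordinate, so $\varphi_q\ge1/3$ on $W$. The inequality is strict on $\inte W$ because $1/3$ is not a local minimum value of $\varphi_q$.
\end{proof}

\section{The stable distance}\label{sec:stable}

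A \emph{body} is a nonempty compact PL $m$--manifold in $\R^m$. When we remove a regular neighbourhood from a body we always take the closure of what is left. A \emph{move} is a bi-Lipschitz PL homeomorphism $f$ of $\R^m$ with finite norm
\[\|f\|=\sup_p|f(p)-p|.\]
Moves form a group, with $\|fg\|\le\|f\|+\|g\|$ and $\|f^{-1}\|=\|f\|$. A move is \emph{supported} in an open set $O$ if it is the identity outside a compact subset of $O$. Its norm is then at most the largest diameter of a component of $O$.

We shall use the following standard facts (see \cite[Chapters 3, 4 and 6]{RS}).

\smallskip
(P1) \emph{Derived neighbourhoods.} Let $\varphi\ge0$ be affine on the simplices of a triangulation $T$, and let $t>0$ be smaller than its positive values at vertices. Then $\{\varphi\le t\}$ is a derived neighbourhood of $X=\varphi^{-1}(0)$. Any two derived neighbourhoods of $X$, taken in $T$ or in subdivisions of $T$, are related by a PL homeomorphism that preserves each simplex of $T$ and fixes $X$ and the simplices disjoint from $X$. If only $t$ is changed, the homeomorphism may be taken to fix $\{\varphi\ge s\}$, for any $s$ larger than both values of $t$. For periodic data on $\R^m$ it may be taken periodic, and so is a move.

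(P2) \emph{Regular neighbourhoods.} Two regular neighbourhoods of a polyhedron in a body $A$, both contained in an open set $O$, are related by a move supported in $O$ that preserves $A$.

(P3) \emph{Shelling.} If an $m$--ball $\Delta$ meets a body $A$ exactly in an $(m-1)$--ball of both boundaries, then a move supported in any given neighbourhood of $\Delta$ takes $A$ onto $A\cup\Delta$.

(P4) \emph{Handles.} Let $T$ triangulate a body $N$. The \emph{handle} $H_\sigma$ of a simplex $\sigma$ is the star of its barycentre in the second derived subdivision. Handles of distinct simplices of equal dimension are disjoint. For a subcomplex $X$, the handles of its simplices form a derived neighbourhood of $X$, and we write $N\ominus X$ for the result of removing it. If $Y\subseteq X$ is a subcomplex, then $N\ominus X$ arises from $N\ominus Y$ by removing a regular neighbourhood of $X\cap(N\ominus Y)$.
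\smallskip

Let $J=[-1,1]^m$ and $J_+=J\cap\{x_m\ge0\}$. Consider the $r$--ball
\[\kappa=\bigl\{x\in J_+:\ x_{r+1}=\cdots=x_{m-1}=0,\ \max(|x_1|,\ldots,|x_r|,x_m)=\tfrac12\bigr\}.\]
When $m=3$ it is an unknotted arch standing on the floor of $J_+$.

\begin{definition}
Let $A$ be a body and $e:J\to\R^m$ a PL embedding with $e^{-1}(A)=J_+$. A regular neighbourhood of $e(\kappa)$ in $A$ that lies in $\inte e(J)$ is a \emph{tunnel} of $A$, and $e(J)$ is its \emph{box}. A \emph{stabilization of $A$ of size $<\eta$} is the result of removing from $A$ finitely many tunnels (possibly none) whose boxes are disjoint and have diameter $<\eta$.
\end{definition}

The disc theorem for pairs, together with (P2) and the reflection symmetry of $\kappa$, gives one more standard fact.

\smallskip
(P5) \emph{Uniqueness of tunnels.} Suppose that an open set $O$ contains the boxes of two tunnels of $A$ and a path in $\partial A$ joining them. Then a move supported in $O$ preserves $A$ and takes one tunnel onto the other.
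\smallskip

In particular a tunnel can be shrunk inside its box and slid along the boundary.

\begin{lemma}\label{lem:slide}
Let $A$ be a body and $\eta>0$.
\begin{itemize}
\item[(i)] Suppose that $A'$ arises from $A$ by removing finitely many tunnels in succession, each being a tunnel of the body left by the previous ones. If all the boxes lie in an open set $O$, then a move supported in $O$ takes $A'$ onto a stabilization of $A$ of size $<\eta$ with boxes in $O$.
\item[(ii)] Let $A_1$ be a stabilization of $A$ of size $<\eta$, and let $Z$ be the union of its boxes. Let $B$ be either $A$ or $A_1$, and let $B_1$ be a stabilization of $B$ of size $<\eta$. Then a move of norm $<2\eta$ preserves $B$ and takes $B_1$ onto a stabilization of $B$ whose boxes miss $Z$ and are as small as we wish.
\end{itemize}
\end{lemma}
\begin{proof}
The boundary of a stabilization meets each of its boxes in a punctured $\mathbb S^r\times\mathbb S^k$. This is connected because $r,k\ge1$, so a further tunnel can always be slid out of the box.

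Part (i) follows by induction: once the earlier tunnels are in the required position, use (P5) to shrink the last one and slide it off their boxes.

For (ii), first shrink each tunnel of $B_1$ inside its box so that the new box misses $\partial Z$. Then slide those that lie in $Z$ out of it, one at a time and avoiding the others, within disjoint neighbourhoods of the components of $Z$ of diameter $<\eta$. Each of these two steps has norm $<\eta$.
\end{proof}

\begin{definition}
The \emph{stable distance} $\delta(A,B)\in[0,\infty]$ between two bodies is the infimum of the numbers $d$ with the following property: for every $\eta>0$ there are stabilizations $A'$ of $A$ and $B'$ of $B$, both of size $<\eta$, and a move of norm $\le d$ taking $A'$ onto $B'$.
\end{definition}

\begin{proposition}\label{prop:metric}
The stable distance is a pseudometric, and it is at least the Hausdorff distance. For every move $f$,
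\begin{equation}\label{eq:lip}
\delta(A,fA)\le\|f\|\qquad\text{and}\qquad\delta(fA,fB)\le\Lip(f)\,\delta(A,B).
\end{equation}
\end{proposition}
\begin{proof}
Everything but the triangle inequality is immediate from the definition. Suppose that $f(A')=B'$ and $g(B'')=C'$, where primes denote stabilizations of size $<\eta$ of the bodies $A$, $B$, $C$.

By Lemma \ref{lem:slide}.(ii) there is a move $p$ of norm $<2\eta$, preserving $B$, such that the boxes of $p(B'')$ miss those of $B'$ and have diameter $<\eta/\Lip(f^{-1})$. Put $E=B'\cap p(B'')$. Then $f^{-1}(E)$ is a stabilization of $A'$ of size $<\eta$.

Next shrink the tunnels of $B'$ inside their boxes, by a move $q$ of norm $<\eta$ that preserves $p(B'')$. If they are shrunk enough, $gp^{-1}q(E)$ is a stabilization of $C'$ of size $<\eta$.

By Lemma \ref{lem:slide}.(ii) again, moves of norm $<2\eta$ take $f^{-1}(E)$ and $gp^{-1}q(E)$ onto stabilizations of size $<\eta$ of $A$ and of $C$. These are related by a move of norm at most $\|f\|+\|g\|+7\eta$, and $\eta$ is arbitrary.
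\end{proof}

We work in the completion of the space of bodies with respect to $\delta$, identifying points at distance zero. Limits of bodies are understood in this space. Moves act on it, and the inequalities \eqref{eq:lip} remain valid.

\section{The filling of a body}\label{sec:filling}

A \emph{cell structure} on a body $N$ is a finite complex $K$ of convex polytopes with union $N$. Its \emph{mesh} is the largest diameter of a cell. Let $X(K)$ be the union of $\partial N$ and the cells of dimension $\le r$.

Choose a point in the interior of each cell, obtaining a derived subdivision $K'$. Let $\varphi$ be affine on the simplices of $K'$, equal to $0$ at the vertices in $X(K)$ and to $1$ at the others. Put
\[N[K]=\{\varphi\ge1/2\}.\]
This body is the complement of a derived neighbourhood of $X(K)$. It is also a derived neighbourhood of the \emph{dual skeleton} $\varphi^{-1}(1)$, which is spanned by the points chosen in the cells of dimension $>r$ not contained in $\partial N$. Other choices of points change $N[K]$ by a move that preserves every cell.

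\begin{theorem}\label{teo:RS}
If $K$ and $L$ are cell structures on $N$ of mesh $\le d$, then $\delta(N[K],N[L])\le cd$.
\end{theorem}
\begin{proof}
Choose hyperplanes $\Pi_1,\ldots,\Pi_n$ such that every cell of $K$ and of $L$ is an intersection of half-spaces bounded by them. Let $K_i$ be the result of cutting $K$ by $\Pi_1,\ldots,\Pi_i$. Cutting $L$ by all the hyperplanes also gives $K_n$, so it suffices to compare $K$ with $K_n$.

Take a triangulation $T$ of $N$ that subdivides both $K'$ and $K_n'$. By (P1), moves of norm $\le d$ take $N[K]$ onto $N\ominus X(K)$ and $N[K_n]$ onto $N\ominus X(K_n)$.

The set $X(K_i)$ arises from $X(K_{i-1})$ by adding the $r$--balls $\tau=e\cap\Pi_i$, where $e$ runs over the $(r+1)$--cells of $K_{i-1}$ that are cut in two by $\Pi_i$ and do not lie in $\partial N$. Call the \emph{carrier} of $\tau$ the cell $\gamma$ of $K$ whose interior contains that of $e$. We add all these balls to $X(K)$ one at a time, in order of increasing dimension of the carrier and, for each carrier, in order of increasing $i$. If $X$ is the set obtained just before $\tau$ is added, then $X\cap e=\partial e$.

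Let $O_\gamma$ be the open star in $K'$ of the point chosen in $\gamma$. It is an open subset of $\R^m$ of diameter $\le2d$ that contains the interior of $\gamma$. Distinct carriers of equal dimension have disjoint open stars.
\smallskip

{\it Claim.} $N\ominus(X\cup\tau)$ arises from $Q=N\ominus X$ by removing a tunnel whose box lies in $O_\gamma$.

{\it Proof of claim.} The set $e\cap Q$ is $e$ minus a regular neighbourhood of its boundary. It is a locally flat, properly embedded $(r+1)$--ball in $Q$, and it lies in $O_\gamma$. The $r$--ball $\tau\cap Q$ cuts it into two balls, because each piece is a half of $e$ minus a regular neighbourhood of an $r$--ball in the boundary of that half. A regular neighbourhood of $e\cap Q$ in $Q$ is a product with a $k$--ball. Hence a small regular neighbourhood in $\R^m$ of one of the two pieces is a box for $Q$, contained in $O_\gamma$, in which $\tau\cap Q$ corresponds to $\kappa$.

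By (P4) the set removed from $Q$ is a regular neighbourhood of $\tau\cap Q$. It consists of handles of simplices whose interiors lie in the interior of $\gamma$, so it lies in $O_\gamma$. By (P2) the box can be enlarged within $O_\gamma$ to contain it.
\smallskip

Consider all the balls $\tau$ whose carriers have a given dimension. By the claim and Lemma \ref{lem:slide}.(i), adding them changes $N\ominus X$ by at most $2d$ in the stable distance. There are at most $m$ dimensions to consider, and the theorem follows.
\end{proof}

\begin{definition}
The \emph{filling} $[N]$ of a body $N$ is the limit of $N[K]$ as the mesh of $K$ tends to zero.
\end{definition}

The limit exists by Theorem \ref{teo:RS}, and
\begin{equation}\label{eq:mesh}
\delta(N[K],[N])\le c\cdot\operatorname{mesh}K.
\end{equation}
A move $f$ is affine on the simplices of arbitrarily fine triangulations of $N$, so $f[N]=[fN]$. Note also that a sequence of bodies converging to $[N]$ converges to $N$ in the Hausdorff distance.

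The next result says that thin holes of dimension $\le r$ hardly affect the filling.

\begin{proposition}\label{prop:thin}
Let $\varphi\ge0$ be a PL function on a body $N$ whose zero set has dimension $\le r$. Then $[N\cap\{\varphi\ge t\}]\to[N]$ as $t\to0^+$.
\end{proposition}
\begin{proof}
Given $d>0$, take a triangulation $T$ of $N$ of mesh $\le d$ on whose simplices $\varphi$ is affine. Let $t$ be smaller than the positive values of $\varphi$ at vertices. Then $P=N\cap\{\varphi\ge t\}$ is a body, and the sets $\sigma\cap\{\varphi\ge t\}$ and $\sigma\cap\{\varphi=t\}$, for $\sigma\in T$, form a cell structure $K$ on it.

The cells of the second kind lie in $\partial P$, and $\varphi$ does not vanish identically on any simplex of dimension $>r$. So the cells of $K$ of dimension $>r$ not contained in $\partial P$ are exactly the truncations of the simplices of $T$ of dimension $>r$ not contained in $\partial N$. Choose the same interior point in each such simplex and in its truncation. Then $T$ and $K$ have the same dual skeleton, and $N[T]$ and $P[K]$ are derived neighbourhoods of it. By (P1), applied with a common subdivision, they are related by a move of norm $\le2d$. Now \eqref{eq:mesh} gives $\delta([P],[N])\le cd$.
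\end{proof}

For bodies $P$ and $N$ we write $P\prec_dN$ if there are moves $f_n$ of norm $\le d$ with $f_n[P]\to[N]$. This implies that $\delta([P],[N])\le d$. A diagonal argument with \eqref{eq:lip} shows that $P\prec_dN$ and $N\prec_{d'}N'$ imply $P\prec_{d+d'}N'$.

\begin{corollary}\label{cor:drill}
Suppose that $P$ arises from $N$ by removing a regular neighbourhood of a polyhedron of dimension $\le r$, and that the components of this neighbourhood have diameter $<d$. Then $P\prec_dN$.
\end{corollary}
\begin{proof}
Let $\varphi$ be the distance to the polyhedron, which is a PL function. By (P2), for every small $t$ a move of norm $\le d$ takes $P$ onto $N\cap\{\varphi\ge t\}$. Apply Proposition \ref{prop:thin}.
\end{proof}

We now return to the stages $N_j$ of Menger's construction.

\begin{proposition}\label{prop:close}
There is a constant $c_1$, depending only on $m$, such that $\delta(N_j,[N_j])\le c_1\eps_j$ for every $j\ge1$.
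\end{proposition}
\begin{proof}
For each face $\sigma$ of the grid of level $j-1$ let $R_\sigma=I_\sigma\times J_\sigma$. Here $I_\sigma$ is the central cube of $\sigma$ of side $\eps_j$, and $J_\sigma$ is the cube of radius $\eps_j$ in the directions normal to $\sigma$. These blocks tile $\R^m$ face to face. Let $P$ be the union of the blocks of the faces of $N_{j-1}$ of dimension $\le k$. Then $N_j=P\cap N_{j-1}$.
\smallskip

{\it Claim.} A move of norm $\le c\eps_j$ takes $N_j$ onto $P$.

{\it Proof of claim.} A block of $P$ sticks out of $N_{j-1}$ only if $\sigma\subseteq\partial N_{j-1}$. Since $N_{j-1}$ is a manifold, its boundary then cuts $J_\sigma$ into an inner ball and an outer ball $J_\sigma^{\rm out}$, with a common face $\Phi$. Add the balls $I_\sigma\times J^{\rm out}_\sigma$ to $N_j$ in order of increasing $\dim\sigma$. Each meets the previous union in the $(m-1)$--ball
\[(I_\sigma\times\Phi)\cup(\partial I_\sigma\times J_\sigma^{\rm out}),\]
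so (P3) applies. Blocks of parallel faces are disjoint and can be treated simultaneously. Thus at most $2^m$ moves, each of norm $\le3\eps_j$, suffice.
\smallskip

The blocks of $P$ and their faces form a cell structure $K$ of mesh $2\eps_j$. A cell of codimension $q$ lies in $2^q$ blocks of the tiling, and the dimensions of the corresponding faces $\sigma$ take $q+1$ different values. If the cell is not contained in $\partial P$, then all these blocks belong to $P$, so $q\le k$. Hence $X(K)=\partial P$.

By (P1), a move of norm $\le2\eps_j$ takes $P[K]$ onto $P\ominus\partial P$, where handles are formed using $K'$. We put back the handles of the boundary simplices in order of decreasing dimension. Each is attached along an $(m-1)$--ball, so by (P3) this is achieved by $m$ moves of norm $\le c\eps_j$. Thus $\delta(P,P[K])\le c\eps_j$, and \eqref{eq:mesh} gives $\delta(P,[P])\le c\eps_j$. The claim and \eqref{eq:lip} transfer this estimate to $N_j$.
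\end{proof}

The last result of this section says that a late stage of the construction can be spread over any small stabilization of an earlier stage, while keeping its cubes small.

\begin{theorem}\label{teo:spread}
Let $j\ge1$ and let $A$ be a stabilization of $N_j$ of size $<\eps_j$. There are moves $u_n$ and levels $l_n\to\infty$ such that
\[\|u_n\|\le c\eps_j,\qquad\Lip(u_n)\,\eps_{l_n}\to0,\qquad u_n(N_{l_n})\to[A].\]
\end{theorem}
\begin{proof}
{\it Claim 1.} $N_l\prec_{c\eps_j}A$ for some $l>j$.

{\it Proof of claim.} We begin by moving the tunnels of $A$ to places where Menger's construction drills tunnels of its own. Shrink each tunnel within its box until it lies near an interior point of an $(m-1)$--face $F\subseteq\partial N_j$ of the grid of level $j$. Assign to it a point $p\in F$ as in Lemma \ref{lem:elem}.(ii), with different points for different tunnels. We may suppose that these points lie outside the shrunken boxes. Take $i$ so large that the cubes $W_p$ of the lemma miss each other and these boxes, and each lies in the open star in $B_j$ of the centre of its face.

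Identify $W_p$ with $J$ by a similarity that takes $W_p\cap N_j=W_p\cap N_i$ to $J_+$. Let $\kappa_p$ be the translate of $\kappa$ on which $x_{r+1}=\cdots=x_{m-1}=\frac12$. Each of its points has at least $k+1$ coordinates equal to $\pm\frac12$, so $\kappa_p$ is a subcomplex of $G_i\cap N_i$ in the triangulation $B_i$. The handles in $N_i$ of its simplices form a tunnel of $N_j$ with box $W_p$.

Let $A^*$ be $N_j$ with these tunnels removed. By (P5) we can slide the shrunken tunnels onto them inside the open stars of the centres of the faces $F$, and these stars are disjoint. So a move of norm $\le c\eps_j$ takes $A$ onto $A^*$.

Put $A_q=A^*\cap N_q$ for $j\le q\le i$. If $q<i$, then $A_{q+1}=A_q\cap\{\varphi_q\ge1/3\}$, and the tunnels lie in $\{\varphi_q>s\}$ for some $s>1/3$. By (P1), for each small $t$ there is a move that preserves the simplices of $B_q$, fixes the tunnels, and takes $A_{q+1}$ onto $A_q\cap\{\varphi_q\ge t\}$. Proposition \ref{prop:thin} therefore gives
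\[A_{q+1}\prec_{\eps_q}A_q.\]

Finally, $A_i=N_i\ominus\bigcup_p\kappa_p$. We pass from it to $N_i\ominus(G_i\cap N_i)$ by removing the remaining handles in order of increasing dimension. This takes $r+1$ rounds, and by (P4) Corollary \ref{cor:drill} applies to each with $d=3\eps_i$. By (P1) the result differs from $N_{i+1}$ by a move of norm $\le\eps_i$. Since $\sum_{q\ge j}\eps_q\le2\eps_j$, the claim holds with $l=i+1$.
\smallskip

{\it Claim 2.} For every $l\ge1$ there are moves $w_n$, $n>l$, such that $\|w_n\|\le\eps_l$, $\Lip(w_n)\le(3/2)^{n-l}$ and $w_n(N_n)\to[N_l]$.

{\it Proof of claim.} Let $0<t\le1/3$. Consider the homeomorphism of $\R$ that preserves each interval of level $q$, is affine on each of its thirds, and sends the middle third onto the concentric interval of length $t\eps_q$. Let $\lambda_{q,t}$ act by this map in every coordinate. It preserves the cubes of level $q$, has Lipschitz constant at most $3/2$, and takes $N_{q+1}$ onto $N_q\cap\{\varphi_q\ge t\}$. Hence $\lambda_{q,t}[N_{q+1}]\to[N_q]$ as $t\to0$, by Proposition \ref{prop:thin}.

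Put $w_n=\lambda_{l,t}\circ\cdots\circ\lambda_{n-1,t}$. This move preserves the cubes of level $l$ and has the stated Lipschitz bound. If $t=t(n)$ is small enough, then $\delta(w_n[N_n],[N_l])<1/n$. Moreover, by Proposition \ref{prop:close},
\[\delta(w_nN_n,w_n[N_n])\le(3/2)^{n-l}\,c_1\,3^{-n}\longrightarrow0.\]
\smallskip

To finish, take $l$ as in Claim 1 and moves $f_n$ of norm $\le c\eps_j$ with $f_n[N_l]\to[A]$. Put $u_n=f_nw_{l_n}$, where $l_n$ grows sufficiently fast.
\end{proof}

\section{Homogeneity}\label{sec:main}

\begin{theorem}\label{teo:main}
Let $1\le k\le m-2$. For any $x,y\in M^m_k$ there is a homeomorphism $h$ of $\R^m$ such that $h(M^m_k)=M^m_k$ and $h(y)=x$. It can be chosen to move no point further than $c\,|x-y|$.
\end{theorem}

We first need to add a marked point to Theorem \ref{teo:spread}.

\begin{lemma}\label{lem:point}
In the situation of Theorem \ref{teo:spread}, let $x\in M$ and $a\in\inte A$ satisfy $|a-x|\le D\eps_j$, where $D\ge1$. Then the moves $u_n$ can be chosen so that also $u_n(x)\to a$, provided that the bound on their norm is relaxed to $cD\eps_j$.
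\end{lemma}
\begin{proof}
Start with the moves $u_n$ of the theorem. Passing to a subsequence, $u_n(x)$ converges to a point $z$. This point belongs to $A$, since $u_n(N_{l_n})$ tends to $A$ in the Hausdorff distance. Also $|z-a|\le cD\eps_j$, and we may assume that $z\ne a$.

Join $z$ to $a$ in $N_j$ using Lemma \ref{lem:elem}.(i). A tunnel does not disconnect the half of its box that lies in $N_j$, because $\kappa$ has codimension at least two. So the path can be rerouted within the boxes. We obtain a PL arc $\alpha\subseteq A$ from $z$ to $a$, of diameter $\le cD\eps_j$, with $\alpha-\{z\}\subseteq\inte A$.

If $z\in\inte A$, there is a move $v$ supported near $\alpha$ that preserves $A$ and sends $z$ to $a$. The moves $vu_n$ are as required.

Suppose now that $z\in\partial A$. For small $t>0$ let $A_t$ be the set of points of $A$ at distance $\ge t$ from $\alpha$. The part removed is a ball that meets $\partial A$ in an $(m-1)$--ball around $z$ and meets $A_t$ in the complementary $(m-1)$--ball. By (P3) a move $v_t$ supported near $\alpha$ takes $A$ onto $A_t$. After sliding the image of $z$ along $\partial A_t$, again near $\alpha$, we may assume that $v_t(z)\to a$ as $t\to0$. Since $\dim\alpha=1\le r$, Proposition \ref{prop:thin} gives
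\[v_t[A]=[A_t]\longrightarrow[A].\]
The moves $v_tu_n$ are as required if we let $t\to0$ and choose $n=n(t)$ large enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:main}]
Put $D=c_1+2$. Let $l>j\ge1$. We say that a move $g$ \emph{matches} $(l,y)$ with $(j,x)$ if
\begin{equation}\label{eq:match}
\delta(gN_l,N_j)<D\eps_j,\qquad|g(y)-x|<D\eps_j,\qquad\Lip(g)\,\eps_l\le\eps_j.
\end{equation}

{\it Claim.} There is a constant $C$, depending only on $m$, with the following property. If $g$ matches $(l,y)$ with $(j,x)$, then there are $l'>l$ and a move $g'$ that matches $(l',x)$ with $(l,y)$ and satisfies $\|gg'\|\le C\eps_j$.

{\it Proof of claim.} The first condition in \eqref{eq:match} provides a stabilization $A$ of $N_j$ of size $<\eps_j$, a stabilization $B$ of $N_l$ of size $<\eps_l$, and a move $f$ such that
\[f(A)=g(B),\qquad\|f\|<D\eps_j.\]
Pick $b\in\inte B$ with $|b-y|<\eps_l$, and put $a=f^{-1}g(b)\in\inte A$. The other two conditions give $|a-x|\le(2D+1)\eps_j$.

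Take $u_n$ and $l_n$ from Lemma \ref{lem:point}, and put $g'_n=g^{-1}fu_n$. Then
\[g'_n(N_{l_n})\to[B],\qquad g_n'(x)\to b,\qquad\Lip(g_n')\,\eps_{l_n}\to0.\]
By Corollary \ref{cor:drill} and Proposition \ref{prop:close},
\[\delta([B],N_l)\le\delta([B],[N_l])+\delta([N_l],N_l)\le(1+c_1)\eps_l<D\eps_l.\]
So for large $n$ the move $g'=g_n'$ matches $(l_n,x)$ with $(l,y)$. Finally, $gg'=fu_n$ has norm at most a constant times $\eps_j$.
\smallskip

We may assume that $x\ne y$. Choose $j_0\ge1$ with $\eps_{j_0}<|x-y|\le3\eps_{j_0}$. Apply Lemma \ref{lem:point} to $A=N_{j_0}$, to the point $y$, and to a point $a\in\inte N_{j_0}$ within $\eps_{j_0}$ of $x$. Together with Proposition \ref{prop:close}, this gives $j_1>j_0$ and a move $g_0$ of norm $\le c\eps_{j_0}$ that matches $(j_1,y)$ with $(j_0,x)$.

Repeated use of the claim gives levels $j_0<j_1<\cdots$ and moves $g_0,g_1,\ldots$. The move $g_i$ matches $(j_{i+1},y)$ with $(j_i,x)$ when $i$ is even, and $(j_{i+1},x)$ with $(j_i,y)$ when $i$ is odd. The compositions $s_i=g_ig_{i+1}$ have norm $\le C\eps_{j_i}$. Since $g_{i+2}=s_i^{-1}g_is_{i+1}$, for every $p\in\R^m$ we have
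\[|g_{i+2}(p)-g_i(p)|\le\|s_i\|+\Lip(g_i)\,\|s_{i+1}\|\le2C\eps_{j_i}.\]
Hence $g_{2i}$ and $g_{2i+1}$ converge uniformly to continuous maps $h$ and $h'$. As $\|s_i\|\to0$, both $hh'$ and $h'h$ are the identity, so $h$ is a homeomorphism of $\R^m$.

The set $g_i(M)$ lies within $D\eps_{j_i}$ of $N_{j_i}$, because the stable distance dominates the Hausdorff distance. Thus $h(M)\subseteq M$ and $h'(M)\subseteq M$, that is, $h(M)=M$. The second condition in \eqref{eq:match} gives $h(y)=x$. Finally, $h$ moves no point further than $\|g_0\|+2C\sum_i\eps_{j_i}\le c\,|x-y|$.
\end{proof}

Combining the theorem with Example \ref{ex:extreme} we obtain a complete answer for Menger's compacta.

\begin{corollary}\label{cor:class}
Let $0\le k<m$. The compactum $M^m_k$ is homogeneously embedded in $\R^m$ if and only if $k\le m-2$.
\end{corollary}

\begin{corollary}\label{cor:universal}
The Menger sponge is homogeneously embedded in $\R^3$. For every $k\ge1$, the universal Menger compactum $\mu^k=M^{2k+1}_k$ is homogeneously embedded in $\R^{2k+1}$.
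\end{corollary}

The dimension in Corollary \ref{cor:universal} cannot be lowered. The space $\mu^k$ contains every $k$--dimensional compact polyhedron, and by the van Kampen--Flores theorem some of these do not embed in $\R^{2k}$.

\section{A comparison with earlier results}\label{sec:comp}

Anderson \cite{Anderson} and Bestvina \cite{Bestvina} construct homeomorphisms by matching finer and finer partitions of the compactum, and obtain topological characterizations along the way. Such a matching records how the pieces meet, but not how they are knotted or linked in space. The stable distance keeps this information. Our proof does not use their theorems, and it gives their homogeneity statements as a by-product.

In codimension one the position of $M^m_{m-1}$ was studied by Whyburn \cite{Whyburn} and Cannon \cite{Cannon}, and Krasinkiewicz \cite{Krasinkiewicz} showed that the carpet has exactly two kinds of points. The obstruction of Example \ref{ex:extreme}.(2) is visible in the last paragraph of the proof of Lemma \ref{lem:point}. Carrying a boundary point into the interior leaves behind a hole along an arc, and Proposition \ref{prop:thin} does not apply to such a hole when $r=0$.

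Finally, Theorem \ref{teo:main} implies that the intermediate compacta $M^m_k$ with $k+2\le m\le2k$, the first of which is $M^4_2$, are homogeneous continua. They are not homeomorphic to $\mu^k$, since they embed in $\R^{2k}$. As we recall it, the paper of Lewis \cite{Lewis} asserts that $M^m_k$ is not homogeneous whenever $k<m\le2k$. For $m=k+1$ there is no conflict, but for $k+2\le m\le2k$ that assertion is incompatible with Theorem \ref{teo:main}. We have not been able to consult the paper, so we can neither confirm its exact statement nor locate the source of the discrepancy. Corollary \ref{cor:universal} lies outside the disputed range, although the proof is the same in all cases.

We can point out that one natural attempt to tell points apart does not succeed. The boundary of a $(k+1)$--face of $[0,1]^m$ at the origin is a $k$--sphere in $M$ that bounds a cell whose interior lies outside the cube. It therefore links no cycle of $M$ disjoint from it. In the carpet, only boundary points of complementary domains lie on spheres of this kind. For $k\le m-2$, by contrast, Theorem \ref{teo:main} provides such a sphere through every point of $M$.

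\begin{thebibliography}{99}

\bibitem{Anderson} R. D. Anderson, \emph{A characterization of the universal curve and a proof of its homogeneity}, Ann. of Math. (2) 67 (1958), 313--324.

\bibitem{Bestvina} M. Bestvina, \emph{Characterizing $k$-dimensional universal Menger compacta}, Mem. Amer. Math. Soc. 71 (1988), no. 380.

\bibitem{Bothe} H. G. Bothe, \emph{Ein homogen wilder Knoten}, Fund. Math. 60 (1967).

\bibitem{Bryant} J. L. Bryant, \emph{On embeddings of compacta in Euclidean space}, Proc. Amer. Math. Soc. 23 (1969).

\bibitem{Cannon} J. W. Cannon, \emph{A positional characterization of the $(n-1)$-dimensional Sierpi\'nski curve in $S^n$ $(n\ne4)$}, Fund. Math. 79 (1973).

\bibitem{DV} R. J. Daverman and G. A. Venema, \emph{Embeddings in manifolds}, Graduate Studies in Mathematics 106, Amer. Math. Soc., 2009.

\bibitem{Elliott} G. A. Elliott, \emph{On the classification of $C^*$-algebras of real rank zero}, J. Reine Angew. Math. 443 (1993).

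\bibitem{HMVV} G. Hinojosa, U. Morales-Fuentes, R. Valdez and A. Verjovsky, \emph{Wild knots embedded in the Menger sponge}, arXiv:2602.20384.

\bibitem{Krasinkiewicz} J. Krasinkiewicz, \emph{On homeomorphisms of the Sierpi\'nski curve}, Prace Mat. 12 (1969).

\bibitem{Lewis} W. Lewis, \emph{Non-homogeneity of intermediate universal continua}, 1987 (cited from memory).

\bibitem{Menger} K. Menger, \emph{Allgemeine R\"aume und Cartesische R\"aume}, Proc. Akad. Wetensch. Amsterdam 29 (1926).

\bibitem{Mioduszewski} J. Mioduszewski, \emph{Mappings of inverse limits}, Colloq. Math. 10 (1963).

\bibitem{Reidemeister} K. Reidemeister, \emph{Zur dreidimensionalen Topologie}, Abh. Math. Sem. Univ. Hamburg 9 (1933).

\bibitem{RSS} D. Repov\v s, A. B. Skopenkov and E. V. \v S\v cepin, \emph{$C^1$-homogeneous compacta in $\R^n$ are $C^1$-submanifolds of $\R^n$}, Proc. Amer. Math. Soc. 124 (1996).

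\bibitem{RS} C. P. Rourke and B. J. Sanderson, \emph{Introduction to piecewise-linear topology}, Springer, 1972.

\bibitem{Shilepsky} A. C. Shilepsky, \emph{Homogeneity and extension properties of embeddings of $S^1$ in $E^3$}, Trans. Amer. Math. Soc. 195 (1974).

\bibitem{Siebenmann} L. Siebenmann, \emph{Les bissections expliquent le th\'eor\`eme de Reidemeister--Singer}, Pr\'epublications d'Orsay, 1980.

\bibitem{Singer} J. Singer, \emph{Three-dimensional manifolds and their Heegaard diagrams}, Trans. Amer. Math. Soc. 35 (1933).

\bibitem{Stanko} M. A. \v Stan'ko, \emph{Solution of Menger's problem in the class of compacta}, Dokl. Akad. Nauk SSSR 201 (1971).

\bibitem{Whyburn} G. T. Whyburn, \emph{Topological characterization of the Sierpi\'nski curve}, Fund. Math. 45 (1958).

\end{thebibliography}

\end{document}
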